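\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}

\title{Unions of Fat Triangles and More Fat Objects,\\ with Inverse-Ackermann Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1994, Matou\v sek, Pach, Sharir, Sifrony, and Welzl showed that the union of $n$ fat triangles in the plane has complexity $O(n\log\log n)$, and that $\Omega(n\alpha(n))$ can be attained. Twenty years later, Aronov, de Berg, Ezra, and Sharir lowered the upper bound to $O(n\log^*n)$, and proved a bound of $n2^{O(\log^*n)}$ for locally fat objects. Two questions remained: (i) is the lower bound for triangles the true answer? and (ii) does an inverse-Ackermann-type bound hold for general locally fat objects?

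We show that the answer to both is yes. The union of $n$ fat triangles has complexity $O(n\alpha(n))$, which is \emph{tight}. More generally, the union of $n$ locally fat objects of constant description complexity, whose boundary arcs pairwise cross at most $s$ times, has complexity $O(\lambda_{s+2}(n))$. Here $\lambda_t(n)$ is the maximum length of a Davenport--Schinzel sequence of order $t$.

The proofs are short. They use quadtree-aligned objects, the Z-order, and a packing argument.
\end{abstract}

\section{Introduction}

The \emph{union complexity} of a family of planar objects is the number of vertices on the boundary of their union. It governs the performance of algorithms for motion planning, range searching, and geometric set cover, and has been studied since the 1980s (see the survey~\cite{APS}). For $n$ arbitrary triangles it can be quadratic, but the known examples use long and thin triangles. This suggests restricting attention to \emph{fat} objects. A triangle is \emph{$\gamma$-fat} if all its angles are at least $\gamma$.

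Formally, the boundary of each object consists of a constant number of algebraic arcs of constant degree, called its \emph{sides}. As usual, we assume general position: two boundaries meet only at proper crossings, away from endpoints and singular points, and no three boundaries share a point. Only $O(n)$ features come from single objects, so by a \emph{vertex} we mean a crossing of two boundaries that lies on the boundary of the union.

\paragraph{Previous results.}
Kedem et al.~\cite{KLPS} proved a linear bound for pseudodisks. For fat triangles with $\gamma$ fixed, the following bounds were obtained, where $\alpha(\cdot)$ is the inverse Ackermann function:
\begin{itemize}
\item $O(n\log\log n)$, together with a lower bound of $\Omega(n\alpha(n))$, by Matou\v sek et al.~\cite{MPSSW}. The dependence on $\gamma$ was improved by Pach and Tardos~\cite{PT}.
\item $O(n2^{\alpha(n)}\log^*n)$, by Ezra, Aronov, and Sharir~\cite{EAS}.
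\item $O(n\log^*n)$, by Aronov, de Berg, Ezra, and Sharir~\cite{ABES}.
\end{itemize}
For curved objects, Efrat and Sharir~\cite{ES} proved $O(n^{1+\varepsilon})$ in the fat convex case. Efrat~\cite{Efrat} and de Berg~\cite{dB08,dB10} obtained bounds of the form $n\log^{O(1)}n$ for larger classes. The largest is de Berg's class of \emph{locally fat} objects (Definition~\ref{def:fat}), for which Aronov et al.~\cite{ABES} proved $n2^{O(\log^*n)}$. To our knowledge, the two bounds in~\cite{ABES} were the best known.

\paragraph{Main questions.}
These results leave two gaps.
\begin{enumerate}
\item What is the maximum union complexity of $n$ fat triangles? The lower bound comes from the upper envelope of $n$ segments, and uses nothing that is truly two-dimensional. Can one do better by placing triangles of many sizes throughout the plane?
\item Can the $\log^*n$ be removed for curved and nonconvex objects as well? Envelopes of curved arcs obey Davenport--Schinzel bounds, and one may hope that unions of fat objects do too.
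\end{enumerate}
The difficulty is that a union has no left-to-right order. Its boundary can have linearly many components, at many different scales.

\paragraph{Main new results.}
We settle the first question by proving:
\begin{itemize}
\item an $O_\gamma(n\alpha(n))$ bound for $\gamma$-fat triangles.
\end{itemize}
A subscript on $O$ lists parameters on which the hidden factor may depend. Thus, for each fixed $\gamma<\pi/3$, the maximum is $\Theta(n\alpha(n))$. For the second question, we prove:
\begin{itemize}
\item an $O(\lambda_{s+2}(n))$ bound for locally fat objects whose sides pairwise cross at most $s$ times.
\end{itemize}
This is $n2^{\alpha(n)^{O(1)}}$ for any fixed $s$. For locally fat polygons of constant size we have $s=1$, and the bound is again tight.

\paragraph{More new results.}
Several known reductions turn union bounds into other bounds, and these improve automatically. For fat triangles, we get:
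\begin{itemize}
\item 2-hop spanners of size $O(n\alpha(n)\log n)$ for the intersection graph, by the construction of Chan and Huang~\cite{CH}, instead of $O(n\log n\log^*n)$;
\item a randomized $O(\log\alpha(n))$-approximation for weighted set cover, by quasi-uniform sampling~\cite{CGKS}, instead of $O(\log\log^*n)$.
\end{itemize}
Table~\ref{tbl} compares the old and new union bounds.

\paragraph{Techniques.}
We start from the approach by which Chan and Huang~\cite{CH} built hop spanners of inverse-Ackermann size for fat objects. They align the objects with a quadtree, so that an object crossing the boundary of a cell is large compared to the cell. The large objects at a cell are then merged into a constant number of new objects, and a double recursion over the quadtree gives the bound.

We keep the first two ingredients. We obtain alignment by cutting boundaries into pieces that we call \emph{caps}, rather than by shifting. Within a cell, all large caps with the same orientation merge into a single decreasing chain (Observation~\ref{obs:chain}). The new step is to list the boundary of the union in Z-order. This order traverses each such chain from left to right, at all scales at once, and the resulting list is a Davenport--Schinzel sequence (Lemma~\ref{lem:alt}). The double recursion is then the one already carried out by Hart and Sharir~\cite{HS}.

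The other ingredients have clear precedents. Canonical directions for fat triangles go back to~\cite{MPSSW}, and quadtree-like decompositions were used for unions in~\cite{ABES}. Our charging of a vertex to the smaller of two boundary pieces follows de Berg's density argument~\cite{dB08}. The decomposition in Section~\ref{sec:local} is in the spirit of his treatment of locally fat objects~\cite{dB08,dB10}. Z-orders are a standard tool for proximity problems (see~\cite{CHJ}).

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
 & previous bound~\cite{ABES} & new bound\\\hline
Fat triangles & $O(n\log^*n)$ & $O(n\alpha(n))$, tight\\\hline
Locally fat polygons & $n2^{O(\log^*n)}$ & $O(n\alpha(n))$, tight\\\hline
Locally fat curved objects & $n2^{O(\log^*n)}$ & $O(\lambda_{s+2}(n))$\\\hline
\end{tabular}
\caption{Union complexity for fixed fatness and fixed description complexity.}
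\label{tbl}
\end{table}

\section{Caps in a Quadtree}\label{sec:caps}

Let $\lambda_t(N)$ be the maximum length of a sequence over $N$ symbols with no two equal consecutive terms and no alternating subsequence $abab\cdots$ of length $t+2$. Our upper bounds rely on one external result.

\begin{lemma}[Davenport--Schinzel bounds~\cite{HS,ASS}]\label{lem:ds}
We have $\lambda_3(N)=\Theta(N\alpha(N))$, and $\lambda_t(N)\le N2^{O(\alpha(N)^{t})}$ for every fixed $t$.
\end{lemma}

We also use the fact that $\lambda_t(cN)=O_c(\lambda_t(N))$ for $N\ge2$. To see this, split the alphabet into $O(c)$ groups of at most $N/2$ symbols. Each pair of consecutive terms survives in the restriction of the sequence to some two groups, and each restriction has fewer than $\lambda_t(N)$ changes of symbol.

Fix $0<\gamma\le1$, and let $\delta=2\pi/\lceil50\pi/\gamma\rceil\le\gamma/25$. The \emph{canonical directions} are the unit vectors whose angles are multiples of $\delta$.

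\begin{definition}
A \emph{frame} is an ordered pair $(d,d')$ of consecutive canonical directions, in either rotational order. It defines oblique coordinates $(x,y)$, in which $d=(-1,0)$ and $d'=(0,-1)$. We place the origin so that all objects have positive coordinates. A \emph{cell} of the frame is a set $[i2^k,(i+1)2^k)\times[j2^k,(j+1)2^k)$ for integers $i,j,k$ with $i,j\ge0$.
\end{definition}

There are $O(1/\gamma)$ frames. In this section, the words left, right, above, and below refer to frame coordinates. Distances are always Euclidean. Two cells of one frame are nested or disjoint.

For $\ell>0$, the \emph{$\ell$-cells} are the cells whose side $2^k$ satisfies $\ell/4\le2^k<\ell/2$. An $\ell$-cell has diameter less than $\ell$ and area at least $(\ell^2/16)\sin\delta$. Comparing areas gives the following \emph{packing bound}: a set of diameter at most $c\ell$ meets $O_{c,\gamma}(1)$ of the $\ell$-cells.

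\begin{definition}
For distinct points $p,q$ with nonnegative coordinates, take the smallest cell containing both. Order its four children as top-left, top-right, bottom-left, bottom-right. We write $p\prec q$ if the child containing $p$ comes first. This linear order is the \emph{Z-order} of the frame.
\end{definition}

Two properties are immediate from the definition:
\begin{itemize}
\item[(Z1)] Every cell is an interval of $\prec$.
\item[(Z2)] If $p\ne q$, $x(p)\le x(q)$, and $y(p)\ge y(q)$, then $p\prec q$.
\end{itemize}

\begin{definition}
A \emph{cap} $a$ in a frame consists of a cell $H_a$, called its \emph{home}, and a continuous, strictly decreasing function $f_a:(-\infty,\tau_a]\to\R$. Its \emph{arc} and its \emph{shadow} are
\[
A_a=\{(x,y)\in H_a: x\le\tau_a,\ y=f_a(x)\},\qquad
S_a=\{(x,y)\in H_a: x\le\tau_a,\ y<f_a(x)\}.
\]
Given a family of caps in one frame, a point is \emph{exposed} if it lies in none of their shadows.
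\end{definition}

The next observation says that the caps that are large for a cell behave there like a single object.

\begin{observation}\label{obs:chain}
Let $Q$ be a cell. Let $p\prec q$ be exposed points of $Q$, each on the arc of a cap whose home contains $Q$. Then $x(p)<x(q)$ and $y(p)>y(q)$.
\end{observation}
\begin{proof}
If a point $z$ lies on $A_c$, then every other point of $H_c$ that is at most $z$ in both coordinates lies in $S_c$, because $f_c$ is strictly decreasing. So neither of $p,q$ is at most the other in both coordinates. Hence one of them is strictly to the left of and strictly above the other. By (Z2), that one is $p$.
\end{proof}

We first treat a single frame, and then combine the frames.

\subsection{One Frame: No Alternation of Length $s+4$}

\begin{lemma}\label{lem:alt}
Consider caps in one frame whose arcs pairwise have at most $s\ge1$ common points. Let $P$ be a finite set of exposed points, each on exactly one arc. List $P$ in Z-order, and label each point with its cap. Then the labels contain no alternating subsequence of length $s+4$.
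\end{lemma}
\begin{proof}
Suppose that caps $a$ and $b$ alternate in this way. By (Z1), their homes are not disjoint, so we may assume $H_b\subseteq H_a$. Dropping the first or the last term, we get points
\[
z_1\prec z_2\prec\cdots\prec z_L,\qquad L=s+3,
\]
with $z_i\in A_b$ for odd $i$ and $z_i\in A_a$ for even $i$. Write $z_i=(x_i,y_i)$. By (Z1), all these points lie in $H_b$, except possibly $z_L$ when $L$ is even. Observation~\ref{obs:chain} gives
\[
x_1<\cdots<x_{L-1}\qquad\text{and}\qquad y_1>\cdots>y_{L-1}.
\]

Let $g=f_b-f_a$. Consider an index $i\le L-1$ with $x_i<x_{i+1}$; this includes all $i\le L-2$. Since $z_i$ and $z_{i+1}$ lie on different arcs, both functions are defined at $x_i$. The point $z_i$ lies in both homes, and in neither the arc nor the shadow of the other cap. Hence $g(x_i)>0$ if $i$ is odd, and $g(x_i)<0$ if $i$ is even.

We claim that the alternation of signs continues at $x^*=\min\{x_{L-1},x_L\}$.
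\begin{itemize}
\item Case 1: $x_{L-1}<x_L$. This is the case $i=L-1$ above.
\item Case 2: $x_L\le x_{L-1}$. By Observation~\ref{obs:chain}, $z_L\notin H_b$. So $L$ is even, $z_{L-1}\in A_b$, and $z_{L-2},z_L\in A_a$. The observation applied to $H_a$ gives $x_{L-2}<x_L$. Since $z_{L-1}\prec z_L$, property (Z2) forces $y_L<y_{L-1}$. Therefore
\[
f_a(x_L)=y_L<y_{L-1}=f_b(x_{L-1})\le f_b(x_L).
\]
Thus $g(x^*)>0$, whereas $g(x_{L-2})<0$.
\end{itemize}

So $g$ has alternating signs at $x_1<\cdots<x_{L-2}<x^*$, and it has at least $L-2=s+1$ zeros between them. Each such zero $x$ satisfies $x_i<x<x_{i+1}$ for some $i\le L-2$. Let $y=f_a(x)=f_b(x)$. The point $(x,y)$ lies on a decreasing graph through $z_i$ and on a decreasing graph through $z_{i+1}$, so $y_i>y>y_{i+1}$. It follows that $(x,y)\in H_b\subseteq H_a$. The two arcs thus have $s+1$ common points, a contradiction.
\end{proof}

\subsection{All Frames: $O_\gamma(s\lambda_{s+2}(N))$ Vertices}

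\begin{definition}\label{def:cover}
An \emph{$s$-cover} of a family of objects is a finite set of caps, each in some frame and each belonging to some object, such that:
\begin{itemize}
\item[(a)] the arc of a cap lies in one side of its object, and the shadow lies in the interior of that object;
\item[(b)] the arcs of the caps of an object cover all but finitely many points of its boundary;
\item[(c)] any two arcs in the same frame have at most $s$ common points.
\end{itemize}
\end{definition}

Suppose that we have an $s$-cover with $N$ caps, and that any two sides of different objects cross at most $s$ times. We may assume that there are at least two vertices. Let $\varepsilon$ be less than a quarter of the minimum distance between two vertices.

\begin{center}
{\bf Run Construction}
\end{center}
\begin{enumerate}
\item For each vertex $v$, choose two \emph{samples} within distance $\varepsilon$ of $v$, one on each of the two sides that cross at $v$. Each sample is to lie on no other side and in no other object. By general position, there are infinitely many choices. So we can avoid the finitely many points that are uncovered in (b), and the finitely many points shared by two arcs of one frame.
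\item Assign each sample to a cap whose arc contains it. This cap exists by (b), and its arc lies in the side containing the sample.
\item In each frame, list the samples assigned to its caps in Z-order. Divide the list into maximal blocks of consecutive samples assigned to the same cap. Call these blocks \emph{runs}.
\end{enumerate}

\paragraph{Number of runs.}
A sample lies in the interior of no object, so it is exposed by (a). By Lemma~\ref{lem:alt}, the caps of the successive runs of a frame form a Davenport--Schinzel sequence of order $s+2$. Over all frames, there are thus $O_\gamma(\lambda_{s+2}(N))$ runs.

\paragraph{Charging.}
The two samples of a vertex lie on different objects, and so in different runs. Charge the vertex to the one of these two runs that has the smaller diameter, breaking ties arbitrarily. A run with one sample is charged at most once.

Now fix a run $\rho$ with at least two samples. They come from different vertices, so the diameter $\ell$ of $\rho$ exceeds $2\varepsilon$. Let $D$ be the disk of radius $2\ell$ centered at a sample of $\rho$. If a vertex is charged to $\rho$, then its other run $\rho'$ has a sample in $D$, and has diameter at least $\ell$.

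In the frame of $\rho'$, therefore, some $\ell$-cell $Q$ meeting $D$ contains some but not all samples of $\rho'$. By the packing bound, there are $O_\gamma(1)$ choices for the frame and for $Q$. By (Z1), the samples of that frame in $Q$ are consecutive in the list. So only the first and the last run meeting $Q$ can have samples outside $Q$. This leaves $O_\gamma(1)$ possibilities for $\rho'$.

Finally, $\rho$ and $\rho'$ determine two sides of different objects, and these cross at most $s$ times. Each run is thus charged $O_\gamma(s)$ times.

\begin{theorem}\label{thm:caps}
Consider objects in general position such that any two sides of different objects cross at most $s$ times. If the objects have an $s$-cover with $N$ caps, then their union has $O_\gamma(s\lambda_{s+2}(N))$ vertices.
\end{theorem}

\section{Fat Triangles}\label{sec:tri}

We now construct a $1$-cover of size $O_\gamma(n)$ for $n$ $\gamma$-fat triangles. Decreasing $\gamma$ if necessary, we may assume $\gamma\le1$. For each triangle $T$, we perform the following steps for each of the six ways to name its corners $u,v,w$.

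\begin{center}
{\bf Cap Construction I}
\end{center}
\begin{enumerate}
\item The angle at $u$ exceeds $2\delta$, so two consecutive canonical directions point from $u$ strictly into $T$. Take the first two, $d$ and then $d'$, that are met when rotating from $uv$ toward $uw$. Work in the frame $(d,d')$.
\item The direction $d$ lies strictly between $v-u$ and $d'$. So $v-u$ has a negative $x$-coordinate and a positive $y$-coordinate. The ray from $u$ through $v$ is therefore the graph of a strictly decreasing function $f$ on $(-\infty,x(u)]$.
\item Let $h$ be the half of the side $uv$ that contains $u$, and let $\ell=\frac12|uv|\sin\gamma$. For each $\ell$-cell $H$ that meets $h$, create a cap with home $H$ and function $f$.
\end{enumerate}

\paragraph{Validity.}
The angle at $v$ is between $\gamma$ and $\pi-2\gamma$, so $h$ is at distance at least $\ell$ from the line $vw$. Each home has diameter less than $\ell$, so it lies strictly on the same side of this line as $u$. Hence the arc lies in the side $uv$.

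A point of the shadow has the form $u+\mu(v-u)+\nu d'$ with $\mu\ge0$ and $\nu>0$. It lies in the open angle at $u$ and on the correct side of the line $vw$, so it is interior to $T$. This proves (a). The six halves cover the boundary of $T$, which proves (b).

For (c), two arcs in different sides have at most one common point. Two caps made from the same half have disjoint homes. The two halves of one side use different frames, since $d$ is within angle $\delta$ of $v-u$ for one half and of $u-v$ for the other.

\paragraph{Size.}
The half $h$ has length $\ell/\sin\gamma$. By the packing bound, it yields $O_\gamma(1)$ caps. We now apply Theorem~\ref{thm:caps} with $s=1$, and then Lemma~\ref{lem:ds}.

\begin{theorem}\label{thm:tri}
The union of $n$ $\gamma$-fat triangles in the plane has complexity $O_\gamma(n\alpha(n))$.
\end{theorem}

\paragraph{Remarks.}
The matching lower bound is known~\cite{MPSSW}. Wiernik and Sharir~\cite{WS} constructed $n$ segments whose upper envelope has $\Omega(n\alpha(n))$ vertices. Flatten the construction until the segments are nearly horizontal, and attach an equilateral triangle below each segment. All crossings on the envelope remain on the boundary of the union.

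The hidden factor in Theorem~\ref{thm:tri} is polynomial in $1/\gamma$, and we have not optimized it.

\section{Locally Fat Objects}\label{sec:local}

We use de Berg's notion of fatness~\cite{dB08}, which allows curved and nonconvex objects.

\begin{definition}\label{def:fat}
A compact object $o$ of positive area is \emph{locally $\gamma$-fat} if the following holds for every disk $D$ that is centered in $o$ and does not contain $o$: the component of $D\cap o$ containing the center has area at least $\gamma\cdot\mathrm{area}(D)$.
\end{definition}

Assume that each object has at most $b$ sides, each of degree at most $b$, and that two sides of different objects cross at most $s\ge1$ times. Let $\eta=\gamma/100$, so that $\delta\le4\eta$. We first show that every boundary can be cut into a few nearly straight pieces, each with a fat region behind it.

\begin{lemma}\label{lem:thick}
After removing $O_{b,\gamma}(1)$ points, the boundary of a locally $\gamma$-fat object $o$ splits into $O_{b,\gamma}(1)$ disjoint open arcs, each within one side, with the following property. In suitable Cartesian coordinates $(\xi,\zeta)$, the arc is the graph of a function $g$ on an interval $(0,W)$ with $|g'|\le2\eta$, and the interior of $o$ contains
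\[
Z=\{(\xi,\zeta): 0<\xi<W,\ \ 0<g(\xi)-\zeta<16\eta\min\{\xi,W-\xi\}\}.
\]
\end{lemma}
\begin{proof}
Cut the boundary at the endpoints, singular points, and common points of the sides. Cut it further so that the tangent direction varies by at most $\eta$ along each resulting arc. Since the sides are algebraic, this takes $O_{b,\gamma}(1)$ cuts. By local fatness, $o$ is the closure of its interior. So each arc has the interior of $o$ on one side and the exterior on the other.

Fix one of these arcs. Rotate so that it has a horizontal tangent and $o$ lies just below it. It is then the graph of a function $g$ with $|g'|\le\tan\eta\le2\eta$. Subdivide it at the $\xi$-coordinates of all cut points, and of all points of the boundary with a vertical tangent. There are $O_{b,\gamma}(1)$ such coordinates.

Consider one resulting piece, and translate it to lie over $(0,W)$. Over this interval, the boundary of $o$ consists of disjoint smooth graphs. Let $g_1$ be the next one below $g$, and let $t=g-g_1>0$. The open region between the two graphs is interior to $o$. It suffices to show that $t(\xi)\ge16\eta w$, where $w=\min\{\xi,W-\xi\}$.
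\begin{itemize}
\item Case 1: $|g_1'|>20\eta$ somewhere. The tangent of $g_1$ turns by at most $\eta$, so everywhere $|g_1'|\ge\arctan(20\eta)-\eta\ge18\eta$, with constant sign. Then $t$ is positive and monotone with $|t'|\ge16\eta$. This gives $t(\xi)\ge16\eta w$.
\item Case 2: $|g_1'|\le20\eta$ everywhere. Then $|t'|\le22\eta$. Let $D$ be the disk of radius $w/2$ centered at $(\xi,g(\xi))$. It lies in the open strip over $(0,W)$ and does not contain $o$. The points just above $g$ and just below $g_1$ are exterior to $o$. So the component of $D\cap o$ containing the center lies between the two graphs, and has area at most $w\,(t(\xi)+11\eta w)$. By local fatness, this area is at least $\gamma\pi w^2/4\ge78\eta w^2$. Hence $t(\xi)\ge67\eta w$.\qedhere
\end{itemize}
\end{proof}

For each arc from Lemma~\ref{lem:thick}, we cover the half $h$ over $[W/2,W)$ as follows. The other half is covered by the mirror-image construction.

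\begin{center}
{\bf Cap Construction II}
\end{center}
\begin{enumerate}
\item Extend $g$ continuously to $[0,W]$, and by a constant for $\xi<0$. The result is $2\eta$-Lipschitz on $(-\infty,W]$.
\item Choose consecutive canonical directions $d,d'$ that are, in the coordinates $(\xi,\zeta)$, positive multiples of $(-1,-m)$ and $(-1,-m')$ with $3\eta\le m<m'\le13\eta$. They exist because $\arctan(13\eta)-\arctan(3\eta)>8\eta\ge2\delta$. Work in the frame $(d,d')$.
\item Each chord of the graph of $g$, directed toward smaller $\xi$, is a positive multiple of some $(-1,-\mu)$ with $|\mu|\le2\eta<m$. We have
\[
(-1,-\mu)=\frac{m'-\mu}{m'-m}\,(-1,-m)-\frac{m-\mu}{m'-m}\,(-1,-m'),
\]
where the first fraction exceeds $1$ and the second is positive. So, in the frame, the graph of $g$ is the graph of a continuous, strictly decreasing function $f$ on some $(-\infty,\tau]$.
\item Let $\ell=\eta W$. For each $\ell$-cell $H$ that meets $h$, create a cap with home $H$ and function $f$.
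\end{enumerate}

\paragraph{Validity.}
Every point of a home is within distance $\eta W$ of $h$, and so has $\xi>W/4$. Hence the arc of the cap lies in the graph of $g$ over $(W/4,W]$, which is part of one side.

A point $(\xi,\zeta)$ of the shadow equals $(\xi_1,g(\xi_1))+\nu(-1,-m')$ for some $\xi_1\le W$ and $\nu>0$. In particular, $\nu\le W-\xi$. Its depth $g(\xi)-\zeta$ lies between $(m'-2\eta)\nu$ and $(m'+2\eta)\nu$. So the depth is positive and less than $16\eta(W-\xi)$. Since the point is within distance $\eta W$ of $h$, its depth is also at most $\eta W+2\eta^2W<16\eta\xi$. The point therefore lies in $Z$. This proves (a), and (b) holds by construction.

For (c), arcs of caps of different objects have at most $s$ common points. Within one object, caps made from the same half have disjoint homes. The two halves of one boundary arc use different frames, as their directions $d$ point toward opposite signs of $\xi$. Finally, caps made from different boundary arcs can share only an endpoint of these arcs, and the arc of each cap contains at most one such endpoint.

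\paragraph{Size.}
The half $h$ has diameter at most $W=\ell/\eta$, so it yields $O_\gamma(1)$ caps by the packing bound. We thus have an $s$-cover with $O_{b,\gamma}(n)$ caps, and Theorem~\ref{thm:caps} applies.

\begin{theorem}\label{thm:local}
Consider $n$ locally $\gamma$-fat objects in the plane, each bounded by at most $b$ algebraic arcs of degree at most $b$. If any two arcs of different objects cross at most $s\ge1$ times, then the union has complexity $O_{b,\gamma,s}(\lambda_{s+2}(n))$. For locally $\gamma$-fat polygons with at most $b$ sides, the complexity is $O_{b,\gamma}(n\alpha(n))$.
\end{theorem}

\paragraph{Remarks.}
For polygons and sufficiently small $\gamma$, the bound is tight, by the equilateral triangles of Section~\ref{sec:tri}. For curved objects, it equals the standard bound for the upper envelope of $n$ $x$-monotone arcs that pairwise cross at most $s$ times. We do not prove a matching lower bound for $s\ge2$.

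\section{Open Questions}

The growth in $n$ is now determined for fat triangles, but the joint dependence on $n$ and $\gamma$ is not. The bound in~\cite{ABES} is $O(n\log^*n+(n/\gamma)\log^2(1/\gamma))$, whose first term does not involve $\gamma$. Is the same bound true with $\alpha(n)$ in place of $\log^*n$?

Another question is whether caps can help in three dimensions. For example, can the $O(n^{2+\varepsilon})$ bound for the union of fat tetrahedra be improved to $n^2$ times an inverse-Ackermann-type factor? Our argument does not extend directly, since the exposed part of a cell is then a surface and has no natural linear order.

\end{document}
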